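\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ann}{Ann}

\title[Betti numbers under symmetry]{Betti numbers of odd-dimensional positively curved manifolds with symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C20 (Primary), 55N91, 57S15 (Secondary)}
\keywords{positive curvature, symmetry rank, Betti numbers, Hopf conjecture, Killing fields}

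\begin{document}

\begin{abstract}
An odd-dimensional, positively curved manifold with enough symmetry is expected to be a rational homology sphere.

We prove that an effective, isometric action by a torus of dimension $d$ forces the Betti numbers in degrees $1,\ldots,d-6$ to vanish. The bound is independent of the dimension of the manifold, and nothing is assumed about the isotropy groups or the topology. For $d\geq 7$, we also prove that the manifold is either a rational homology sphere or has homology in at least $d-3$ intermediate degrees of alternating parity. We deduce obstructions for products and connected sums, as well as an injectivity radius estimate.
\end{abstract}

\maketitle

\section*{Introduction}

Positive sectional curvature alone is known to impose very little on the topology of a simply connected manifold, and recent examples show that it imposes less than was hoped. Brendle and Hung \cite{BH} found a positively curved metric on $\s^2\times\s^2$, and Guo, Fang and Lu \cite{GFL} found one on $\s^3\times\s^3$ (see also Wulle \cite{Wulle}). These are counterexamples to the two conjectures of Hopf on positive curvature.

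Symmetry restores rigidity, and Grove's research program asks how much of it is needed. We measure it by the \textit{symmetry rank}, the largest dimension of a torus acting effectively by isometries. Grove and Searle \cite{GS} classified the manifolds of maximal symmetry rank. Wilking \cite{Wilking} computed the cohomology of $n$--manifolds with symmetry rank at least $\frac n6+1$ for large $n$. Kennard \cite{Kennard} and Amann--Kennard \cite{AK} showed that a symmetry rank logarithmic in $n$ controls the cohomology in low degrees and the Euler characteristic.

The first results with a bound independent of $n$ are due to Kennard, Wiemeler and Wilking \cite{KWW}, who computed the rational cohomology of the fixed-point components of $T^5$--actions. Nienhaus \cite{Nienhaus} lowered the rank to four, and Nienhaus and Wulle \cite{NW} proved that rank three suffices for positivity of the Euler characteristic in even dimensions. In odd dimensions, however, the Euler characteristic carries no information, and the torus need not have a fixed point. To pass from the fixed-point sets to the manifold itself, one has had to assume either that certain Betti numbers vanish \cite{KWW} or that the isotropy groups near a fixed point have an odd number of components \cite{KWW2}.

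Our first result requires no such assumption.

\begin{main}\label{thm:A}
If $M$ is a closed, connected, odd-dimensional Riemannian manifold with positive sectional curvature and symmetry rank at least $d$, then
\[b_i(M)=0\quad\text{for all } 0<i\leq d-6.\]
\end{main}

For example, symmetry rank eight implies $b_2(M)=0$ in every odd dimension. The closest unconditional result in the literature is Kennard's \cite{Kennard}, which gives four-periodicity of the rational cohomology up to degree $c$ when the symmetry rank exceeds roughly $2\log_2 n+\frac c2$. It says nothing once the rank is below $2\log_2 n$, and in particular nothing about a fixed torus acting on manifolds of large dimension. Some loss in Theorem \ref{thm:A} is unavoidable. The $13$--dimensional Berger space has symmetry rank four and $b_2=1$, so the optimal constant in place of $6$ is at least $3$.

\smallskip

Our second result involves the Betti numbers in all degrees.

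\begin{main}\label{thm:B}
Let $M^n$ be a closed, connected, odd-dimensional Riemannian manifold with positive sectional curvature and symmetry rank at least $d\geq 7$. Either $M$ is a rational homology sphere, or there exist integers
\[d-5\leq i_1<i_2<\cdots<i_{d-3}\leq n-d+5\]
of alternating parity such that $b_{i_k}(M)\neq0$ for all $k$.
\end{main}

It is proved in \cite{KWW} that $M$ is a rational homology sphere if it is simply connected, has symmetry rank at least eight, and satisfies $b_i(M)=0$ for all odd $i\leq\frac n2$. By Poincar\'e duality, the last condition allows the parity of the degrees $0<i<n$ with $b_i(M)\ne0$ to change only once. Theorem \ref{thm:B} reaches the same conclusion when it changes up to $d-5$ times.

One expects that the second alternative in Theorem \ref{thm:B} never occurs once $d$ exceeds an absolute constant. We do not prove this. To our knowledge it is open even for $d\geq\delta n$ with $\delta>0$ small. We also make no claim about torsion in the homology of $M$.

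\smallskip

We mention two consequences. Amann and Kennard \cite{AK} proved, in even dimensions and under a logarithmic symmetry assumption, that high powers of a manifold, and long connected sums of a manifold with $\chi\neq2$, do not admit positive curvature. In odd dimensions, we obtain bounds on the symmetry rank that do not grow with the number of factors or summands.

\begin{maincor}[Stable Hopf conjecture in odd dimensions]\label{cor:C}
Let $M^n$ be a closed, connected, odd-dimensional Riemannian manifold with positive sectional curvature and symmetry rank $d$.
\begin{itemize}
\item If $M=N\times N'$ with factors of positive dimension, then $d\leq\dim N+5$. In particular, this holds if $M=N\times\cdots\times N$ with more than one factor.
\item If $M=N\#\cdots\#N$, and if $N$ has exactly $s\geq1$ nonzero Betti numbers in degrees $0<i<n$, then $d\leq\max(6,s+3)$.
\end{itemize}
\end{maincor}

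Klingenberg's injectivity radius estimate and the resulting finiteness theorem fail in odd dimensions, as the Aloff--Wallach spaces show. A bounded amount of symmetry restores both.

\begin{maincor}\label{cor:D}
Fix an odd integer $n$ and $\delta>0$. The closed, simply connected Riemannian $n$--manifolds with $\delta\leq\sec\leq1$ and symmetry rank at least eight have a uniform positive lower bound on their injectivity radii, and they fall into finitely many diffeomorphism types.
\end{maincor}

The geometric input for these results is the following. Given an action of a torus $T$ on $M$, let $M_j$ denote the union of the orbits of dimension at most $j$.

\begin{main}\label{thm:E}
If a torus acts isometrically on a closed, connected Riemannian manifold $M$ with positive sectional curvature, then the inclusion $M_j\to M$ is $(j-1)$--connected for all $j\geq1$.
\end{main}

The case $j=1$ is a theorem of Berger \cite{Berger} and Sugahara \cite{Sugahara}. In contrast to Wilking's connectedness lemma \cite{Wilking}, Theorem \ref{thm:E} does not require any fixed-point set to have large dimension.

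\smallskip

We close with a description of the methods and of the layout of the article. Section \ref{sec:Prelim} collects the results we quote, of which the most important is Nienhaus' theorem on $T^4$--actions. In Section \ref{sec:Tools}, we prove Theorem \ref{thm:E}. The starting point is Berger's second variation of the length of a Killing field. We vary the field along with the point, and each parameter contributes one to the Morse index. We then deduce that every subtorus has a connected fixed-point set (Proposition \ref{pro:connected}).

In Section \ref{sec:A}, we view $M_{d-4}$ as an arrangement of rational spheres and compute its homology in low degrees, following the approach of Ziegler and \v{Z}ivaljevi\'c \cite{ZZ} to subspace arrangements. This proves Theorem \ref{thm:A}. The idea of recognizing $M$ from the sets $M_j$ is taken from \cite{KWW}, where equivariant formality plays the role that Theorem \ref{thm:E} plays here. Theorem \ref{thm:B} is proved in Section \ref{sec:B} by adapting a standard argument for almost free torus actions (see \cite{AP}). The corollaries are proved in Section \ref{sec:Cor}.

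\section{Preliminaries}\label{sec:Prelim}

Homology and cohomology are taken with rational coefficients. An inclusion $A\to X$ is called $h$--connected if $A$ meets every component of $X$ and $\pi_i(X,A)=0$ for $1\le i\leq h$ and all base points. In this case, $H_i(A)\to H_i(X)$ is surjective for $i\leq h$. Recall that an odd-dimensional, closed, positively curved manifold is orientable by Synge's theorem.

We use three results about fixed points of torus actions.

\begin{theo}[Berger \cite{Berger}, Sugahara \cite{Sugahara}]\label{thm:Berger}
An isometric torus action on a closed, positively curved manifold has an orbit of dimension at most one.
\end{theo}

\begin{theo}[Nienhaus, {\cite[Theorem A]{Nienhaus}}]\label{thm:Nienhaus}
If $T^4$ acts effectively by isometries on a closed, connected, orientable, positively curved manifold, then each component of the fixed-point set has the rational cohomology of a sphere or of a complex or quaternionic projective space.
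\end{theo}

\begin{theo}[Smith theory, see {\cite[Chapter III]{Bredon}}]\label{thm:Smith}
If a torus acts smoothly on an odd-dimensional rational homology sphere, then the fixed-point set is empty or an odd-dimensional rational homology sphere. In particular, it has at most one component.
\end{theo}

Suppose that a torus $T$ of dimension $d$ acts effectively and isometrically on a closed, connected manifold $M$. A \textit{stratum} is a component of $M^H$ for some subtorus $H\subseteq T$. There are finitely many strata, and each is a closed, $T$--invariant, totally geodesic submanifold of even codimension. For a stratum $N$, let $T_N$ be the identity component of the kernel of the action on $N$, and define the \textit{rank} of $N$ by
\[\rk N=d-\dim T_N.\]
Then $N$ is a component of $M^{T_N}$. Its principal orbits have dimension $\rk N$, so $\dim N\geq\rk N$. A strict inclusion of strata strictly increases the rank, and $M_j$ is the union of the strata of rank at most $j$. We call a stratum \textit{minimal} if it contains no other stratum.

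\begin{lemma}\label{lem:strata}
Assume that $M$ is odd-dimensional and positively curved.
\begin{enumerate}
\item Every minimal stratum has rank at most one.
\item Every stratum of rank at most $d-4$ is an odd-dimensional rational homology sphere.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C$ be a minimal stratum. It contains a point $x$ with $\dim T(x)\leq1$. This is clear if $\dim C=1$, and it follows from Theorem \ref{thm:Berger} otherwise. Let $T_x^0$ be the identity component of the isotropy group. The component of $M^{T_x^0}$ through $x$ has rank at most one and lies in $C$, so it equals $C$.

Now let $\rk N\leq d-4$. A generic circle in $T_N$ has the same fixed-point set as $T_N$, hence so does any four-dimensional subtorus of $T_N$ containing that circle. Since $N$ has odd dimension, the claim follows from Theorem \ref{thm:Nienhaus}.
\end{proof}

Next, we need two facts from topology. A compact, locally contractible subset of a manifold is a Euclidean neighborhood retract (ENR), and this includes all compact sets that are semialgebraic in suitable local coordinates.

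\begin{theo}[Lacher, \cite{Lacher}]\label{thm:Lacher}
A continuous surjection of compact ENRs whose fibers are contractible polyhedra is a homotopy equivalence.
\end{theo}

\begin{theo}[Nerve theorem, see \cite{Bjorner}]\label{thm:nerve}
If a finite simplicial complex is covered by subcomplexes all of whose nonempty intersections are contractible, then it is homotopy equivalent to the nerve of the cover.
\end{theo}

The last two results are needed only for Theorem \ref{thm:B}. The first combines the minimal Hirsch--Brown model and the localization theorem.

\begin{theo}[See \cite{AP}]\label{thm:HB}
Let a torus $K$ act smoothly on a compact manifold $X$, possibly with boundary, and let $q\in X^K$. Set $R=H^*(BK)$.
\begin{enumerate}
\item The module $H_K^*(X,q)$ is the cohomology of $R\otimes H^*(X,q)$ with respect to an $R$--linear differential $\partial$ such that
\[\partial\big(1\otimes H^i(X,q)\big)\subseteq\bigoplus_{k\geq1}R^{2k}\otimes H^{i+1-2k}(X,q).\]
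\item Let $\fp\subseteq R$ be a prime ideal, and let $H\subseteq K$ be the subtorus whose Lie algebra is the common kernel of the linear forms in $\fp$. Restriction induces an isomorphism $H_K^*(X,q)_\fp\cong H^*_K(X^H,q)_\fp$.
\end{enumerate}
\end{theo}

\begin{theo}[Class inequality, Avramov--Buchweitz--Iyengar \cite{ABI}]\label{thm:class}
Let $R$ be a polynomial ring over a field, and let $(D,\partial)$ be a finitely generated differential $R$--module with $H(D)\neq0$. Suppose there are submodules
\[0=D^{-1}\subseteq D^0\subseteq\cdots\subseteq D^\ell=D\]
such that every $D^k/D^{k-1}$ is free and $\partial D^k\subseteq D^{k-1}$. Then $\ell$ is at least the height of the ideal $\Ann_RH(D)$.
\end{theo}

\section{New tools}\label{sec:Tools}

This section contains an index estimate (Proposition \ref{pro:index}), the proof of Theorem \ref{thm:E}, and a connectedness statement for fixed-point sets (Proposition \ref{pro:connected}). We identify elements of the Lie algebra $\ft$ of $T$ with the Killing fields they generate, and we write $\ft_x$ for the isotropy algebra at $x$.

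\begin{prop}\label{pro:index}
Let $T$ act isometrically on a positively curved manifold $M$. Let $\fa\subseteq\ft$ be a linear subspace of dimension $j+1$, and let $S\subseteq\fa$ be the unit sphere of a Euclidean norm $|\cdot|_0$. Every critical point of
\[f:M\times S\to\mathbb{R},\qquad f(x,X)=\tfrac12|X(x)|^2,\]
at which $f>0$ has index at least $j$.
\end{prop}

\begin{proof}
Let $(x,X)$ be such a point. Write $\fa'=T_XS\subseteq\fa$, a space of dimension $j$, and let $V\subseteq T_xM$ be the orthogonal complement of $X(x)\neq0$. Let $A$ denote the skew-symmetric endomorphism $w\mapsto\nabla_wX$ of $T_xM$. Differentiating $f$ along the two factors gives
\begin{equation}\label{eq:crit}
Aw\in V\ \text{ for all } w\in T_xM,\qquad Y(x)\in V\ \text{ for all } Y\in\fa'.
\end{equation}

For $w\in T_xM$ and $Y\in\fa'$, consider the geodesic $s\mapsto(\exp_x(sw),X_s)$ in $M\times S$, where $X_s=X+sY-\frac12s^2|Y|_0^2X+O(s^3)$. As functions on $M$,
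\[\tfrac12|X_s|^2=\tfrac12|X|^2+s\langle X,Y\rangle+\tfrac12s^2\big(|Y|^2-|Y|_0^2|X|^2\big)+O(s^3).\]
Since $X$ is a Killing field,
\[\Hess\big(\tfrac12|X|^2\big)(w,w)=|Aw|^2-\langle R(w,X)X,w\rangle.\]
Since $Y$ is a Killing field commuting with $X$,
\[\langle X,\nabla_wY\rangle=-\langle\nabla_XY,w\rangle=-\langle\nabla_YX,w\rangle=\langle Aw,Y\rangle,\]
so the derivative of $\langle X,Y\rangle$ in the direction $w$ is $2\langle Aw,Y\rangle$. With all fields evaluated at $x$, the Hessian of $f$ is therefore the quadratic form
\[Q(w,Y)=|Aw|^2+4\langle Aw,Y\rangle+|Y|^2-\langle R(w,X)X,w\rangle-|Y|_0^2|X|^2.\]

By \eqref{eq:crit}, the assignment $(w,Y)\mapsto Aw+Y(x)$ defines a linear map $V\oplus\fa'\to V$. Its kernel has dimension at least $j$. On this kernel,
\[Q(w,Y)=-2|Y|^2-\langle R(w,X)X,w\rangle-|Y|_0^2|X|^2.\]
The second term is negative if $w\neq0$, because $w$ is orthogonal to $X(x)$. The third is negative if $Y\neq0$ in $\fa'$. Hence $Q$ is negative definite on the kernel.
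\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:E}]
We may assume $j<\dim T$, since otherwise $M_j=M$. There are only finitely many isotropy algebras, and $\ft_x$ has codimension $\dim T(x)$ in $\ft$. A generic subspace $\fa\subseteq\ft$ of dimension $j+1$ therefore has the property that
\[\fa\cap\ft_x\neq0\quad\Longleftrightarrow\quad x\in M_j.\]
Fix such an $\fa$, define $S$ and $f$ as in Proposition \ref{pro:index}, and set $Z=f^{-1}(0)$.

In exponential coordinates at $x$, the set $Z$ is given by the conditions $X\in S\cap\ft_x$ and $X\cdot v=0$, where $\ft_x$ acts on $v\in T_xM$ by the isotropy representation. Hence $Z$ is a compact ENR. The same holds for $M_j$, and for the intersection of $Z$ with the product of $M$ and a closed hemisphere.

We first show that $Z\to M\times S$ is $(j-1)$--connected. Let $\varepsilon>0$ be a regular value of $f$. Approximate $f$ in the $C^2$ topology by a function that agrees with $f$ near $\{f\leq\varepsilon\}$ and has only nondegenerate critical points outside this set. If the approximation is close enough, these critical points have index at least $j$ by Proposition \ref{pro:index} and compactness. Up to homotopy, $M\times S$ is thus obtained from $\{f\leq\varepsilon\}$ by attaching cells of dimension at least $j$. In particular, $Z$ is nonempty, and any map $(D^i,\partial D^i)\to(M\times S,Z)$ with $i\leq j-1$ can be deformed, relative to the boundary, into $\{f\leq\varepsilon\}$. Since $Z$ is an ENR, some neighborhood of $Z$ deforms into $Z$ relative to $Z$. By Sard's theorem, we can choose $\varepsilon$ so small that $\{f\le\varepsilon\}$ lies in this neighborhood. The claim follows.

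Now choose a linear form $\lambda$ on $\fa$ that does not vanish identically on any of the finitely many nonzero spaces $\fa\cap\ft_x$. Let $S_+=\{X\in S:\lambda(X)\geq0\}$ and $Z_+=Z\cap(M\times S_+)$. The projection $Z_+\to M_j$ is surjective, and its fiber over $x$ is a closed hemisphere in the unit sphere of $\fa\cap\ft_x$. By Theorem \ref{thm:Lacher}, it is a homotopy equivalence. So is the projection $M\times S_+\to M$. The composition
\[(M\times S_+,Z_+)\longrightarrow(M\times S,Z)\longrightarrow(M,M_j)\]
is therefore a homotopy equivalence of pairs. As the middle pair is $(j-1)$--connected, so is $(M,M_j)$.
\end{proof}

\begin{rem}
The estimate is optimal. For the standard action of $T^d$ on $M=\s^{2d-1}$, the orbit space $M_j/T$ is the $(j-1)$--skeleton of a $(d-1)$--simplex, and the orbit map has a section. Hence $H_{j-1}(M_j)\neq0$ for $2\leq j<d$, and the inclusion $M_j\to M$ is not $j$--connected.
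\end{rem}

The next proposition resembles Frankel's theorem, but it has no hypothesis on the dimensions of the fixed-point components.

\begin{prop}\label{pro:connected}
Let a torus $T$ of dimension $d\geq7$ act effectively and isometrically on a closed, connected, odd-dimensional, positively curved manifold $M$. For every subtorus $H\subseteq T$, the set $M^H$ is empty or connected.
\end{prop}

\begin{proof}
By Lemma \ref{lem:strata}, every stratum $N$ of rank at most three is an odd-dimensional rational homology sphere. By Theorem \ref{thm:Smith}, it has the following property:
\begin{equation}\label{eq:star}
N^H \text{ is empty or connected for every subtorus } H\subseteq T.
\end{equation}

Call two minimal strata \textit{joined} if they lie in a common stratum of rank at most two. We claim that this relation is transitive. Suppose that $C\cup C'\subseteq N$ and $C'\cup C''\subseteq N'$, where $C$, $C'$, and $C''$ are minimal and where $N$ and $N'$ have rank at most two.

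If $\rk C'=0$, then $N^{T_C}$ contains $C'$ and has $C$ as a component. By \eqref{eq:star}, we have $C'\subseteq C$. Hence $C=C'$, and there is nothing to prove.

Otherwise $\rk C'=1$, so $T_N$ and $T_{N'}$ have codimension at most one in $T_{C'}$. The torus $(T_N\cap T_{N'})^0$ then has codimension at most three in $T$. The component $L$ of its fixed-point set through $C'$ is a stratum of rank at most three that contains $N$ and $N'$. The torus $H=(T_C\cap T_{C''})^0$ has codimension at most two in $T$. By \eqref{eq:star}, the set $L^H$ is connected, and it contains $C$ and $C''$. These strata therefore lie in one component of $M^H$, which has rank at most two. This proves the claim.

By Theorem \ref{thm:E}, the inclusion $M_2\to M$ is $1$--connected, so $M_2$ is connected. It is a finite union of closed strata of rank at most two. Any two of these that intersect contain a common minimal stratum. By transitivity, any two minimal strata of $M$ are joined.

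Finally, let $N_1$ and $N_2$ be components of $M^H$ for some subtorus $H$. Choose minimal strata $C_i\subseteq N_i$ and a stratum $N$ of rank at most two containing both. By \eqref{eq:star}, $N^H$ is a connected subset of $M^H$ that contains $C_1$ and $C_2$. Hence $N_1=N_2$.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

We prove the following, slightly more precise, statement.

\begin{theo}\label{thm:Aplus}
Let a torus $T$ of dimension $d\geq7$ act effectively and isometrically on a closed, connected, odd-dimensional, positively curved manifold $M$, and set $j=d-4$. Then $H_i(M_j)=0$ and $H_i(M)=0$ for $0<i\leq j-2$. If $T$ has a fixed point, both groups also vanish for $i=j-1$.
\end{theo}

Since Theorem \ref{thm:A} is vacuous for $d\leq6$, it follows from Theorem \ref{thm:Aplus}. By Theorem \ref{thm:E}, the map $H_i(M_j)\to H_i(M)$ is surjective for $i\leq j-1$, so it suffices to prove the assertions about $M_j$.

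Let $P$ be the set of strata of rank at most $j$, ordered by inclusion. For a subset $P'\subseteq P$, let $\Delta(P')$ be the simplicial complex whose simplices are the chains in $P'$. Write $P_{\geq N}$ and $P_{>N}$ for the sets of elements of $P$ that contain $N$ and strictly contain $N$, respectively.

By Proposition \ref{pro:connected}, each stratum $N$ equals $M^{T_N}$. It follows that $N\cap N'=M^{T_NT_{N'}}$ is empty or a stratum. Hence $P$ is closed under nonempty intersections.

The proof has two steps. We show that the complexes associated to $P$ are highly connected, and then we compare $M_j$ with $\Delta(P)$.

\begin{lemma}\label{lem:poset}
\begin{enumerate}
\item If $N\in P$ has rank $k$, then $\tilde H_i(\Delta(P_{>N}))=0$ for all $i\leq j-k-2$.
\item The complex $\Delta(P)$ is contractible if $M^T\neq\emptyset$, and it is $(j-2)$--connected otherwise.
\end{enumerate}
\end{lemma}

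\begin{proof}
In (1), we may assume $k<j$. We first show that every stratum $N'\supsetneq N$ contains a stratum of rank $k+1$ that contains $N$. Choose $x\in N$ and a weight $\alpha$ of the representation of $T_N$ on the normal space of $N$ in $N'$ at $x$. This weight is nonzero, and $T_{N'}\subseteq\ker\alpha$. The fixed-point set of $(\ker\alpha)^0$ is a stratum of rank $k+1$ between $N$ and $N'$, as required.

Taking $N'=M$, we see that $P_{>N}$ is nonempty. Moreover, its minimal elements $A_1,\ldots,A_m$ have rank $k+1$. The subcomplexes $\Delta(P_{\geq A_a})$ cover $\Delta(P_{>N})$. If some of the $A_a$ have a common upper bound in $P$, then they have a least one, since $P$ is closed under nonempty intersections. Every nonempty intersection of these subcomplexes is therefore a cone. By Theorem \ref{thm:nerve}, $\Delta(P_{>N})$ is homotopy equivalent to the nerve of the cover.

Each $T_{A_a}$ has codimension one in $T_N$. For any $s\leq j-k$ of these tori, the identity component of their intersection has codimension at most $k+s\leq j$ in $T$. By Proposition \ref{pro:connected}, its fixed-point set is a single stratum. This stratum belongs to $P$ and contains the corresponding $A_a$. Hence any set of at most $j-k$ vertices spans a simplex of the nerve. The nerve is therefore $(j-k-2)$--connected, which proves (1).

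If $M^T\neq\emptyset$, then $M^T$ is a stratum contained in all the others, so $\Delta(P)$ is a cone. If $M^T=\emptyset$, then the minimal elements of $P$ have rank one by Lemma \ref{lem:strata}. The last two paragraphs then apply to $P$ in place of $P_{>N}$, with $k=0$ and with $T$ in place of $T_N$.
\end{proof}

\begin{lemma}\label{lem:compare}
For all $i\leq j-1$, we have $H_i(M_j)\cong H_i(\Delta(P))$.
\end{lemma}

\begin{proof}
Consider the compact set
\[W=\bigcup_{N\in P}N\times\Delta(P_{\geq N})\subseteq M_j\times\Delta(P).\]
It is an ENR, since the strata through a point are linear subspaces in exponential coordinates. The fiber of the projection $W\to M_j$ over $x$ is the cone $\Delta(P_{\geq N(x)})$, where $N(x)$ is the smallest stratum containing $x$. By Theorem \ref{thm:Lacher}, this projection is a homotopy equivalence.

We analyze the other projection $\pi:W\to\Delta(P)$. The preimage of a point in the open simplex $N_0\subsetneq\cdots\subsetneq N_p$ is a copy of $N_0$. Let $\Delta^k\subseteq\Delta(P)$ be the subcomplex spanned by the strata of rank at least $k$, and let $W^k=\pi^{-1}(\Delta^k)$. These are finite decreasing filtrations with $\Delta^0=\Delta(P)$ and $\Delta^{j+1}=\emptyset$. For $N\in P$, set
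\[G_*(N)=H_*\big(\Delta(P_{\geq N}),\Delta(P_{>N})\big)\cong\tilde H_{*-1}\big(\Delta(P_{>N})\big).\]
By excision and the K\"unneth formula,
\[H_*(W^k,W^{k+1})=\bigoplus_{\rk N=k}H_*(N)\otimes G_*(N),\qquad
H_*(\Delta^k,\Delta^{k+1})=\bigoplus_{\rk N=k}G_*(N),\]
and $\pi_*$ is induced by the augmentations $H_*(N)\to\Q$. In particular, $\pi_*$ is surjective on these groups.

Let $\rk N=k\leq j$. By Lemma \ref{lem:strata}, $N$ is a rational homology sphere, so the kernel of the augmentation lies in degree $\dim N\geq k$. By Lemma \ref{lem:poset}, $G_*(N)$ vanishes in degrees below $j-k$. Hence
\[\pi_*:H_i(W^k,W^{k+1})\to H_i(\Delta^k,\Delta^{k+1})\]
is bijective for $i\leq j-1$ and surjective for $i=j$. By the five lemma and descending induction on $k$, the same holds for $H_i(W^k)\to H_i(\Delta^k)$. The case $k=0$ proves the lemma.
\end{proof}

Lemma \ref{lem:compare} and the second part of Lemma \ref{lem:poset} give the assertions about $M_j$ in Theorem \ref{thm:Aplus}. This completes the proof of Theorem \ref{thm:A}.

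\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

Let $T$ be a torus of dimension $d\geq7$ acting effectively and isometrically on $M^n$, and assume that $M$ is not a rational homology sphere. We remove a ball from $M$ and show that the equivariant cohomology of what remains has small support.

By Theorem \ref{thm:Berger}, some subtorus $K\subseteq T$ of dimension $d-1$ fixes a point $p$. The set $M^K$ has odd dimension, so it contains a second point $q$. Let $X$ be the complement in $M$ of a small open metric ball around $p$, chosen so that $q\in X$. Then $K$ acts on $X$. Since $M$ is orientable,
\[H^i(X,q)\cong H^i(M)\ \text{ for } 0<i<n,\qquad H^i(X,q)=0\ \text{ otherwise}.\]
Set $R=H^*(BK)$, a polynomial ring in $d-1$ variables.

\begin{lemma}\label{lem:height}
The $R$--module $H^*_K(X,q)$ is nonzero, and its annihilator has height at least $d-4$.
\end{lemma}

\begin{proof}
Use the model in Theorem \ref{thm:HB}. A nonzero element of $1\otimes H^*(X,q)$ of lowest degree is a cycle and not a boundary, so the module is nonzero.

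Let $\fp\subseteq R$ be a prime ideal of height at most $d-5$, and let $H\subseteq K$ be the associated subtorus. The linear forms in $\fp$ span a space of dimension at most $d-5$, so $\dim H\geq4$. By Proposition \ref{pro:connected} and Lemma \ref{lem:strata}, the entire set $M^H$ is a rational homology sphere. It contains $p$, and $X^H$ is the complement in $M^H$ of a small ball around $p$. Hence $H^*(X^H,q)=0$, and so $H_K^*(X^H,q)=0$. By Theorem \ref{thm:HB}, we have $H^*_K(X,q)_\fp=0$. As the module is finitely generated, $\fp$ does not contain its annihilator.
\end{proof}

List the degrees $0<i<n$ with $b_i(M)\neq0$ in increasing order. Cut the list wherever the parity changes, and call the resulting blocks $I_0,\ldots,I_\ell$. In the model $D=R\otimes H^*(X,q)$ of Theorem \ref{thm:HB}, define
\[D^k=R\otimes\bigoplus_{i\in I_0\cup\cdots\cup I_k}H^i(X,q).\]
The quotients $D^k/D^{k-1}$ are free. The differential lowers the degree in the second tensor factor by an odd number, so $\partial D^k\subseteq D^{k-1}$. By Theorem \ref{thm:class} and Lemma \ref{lem:height}, we have $\ell\geq d-4$.

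Choosing one degree from each of the first $d-3$ blocks gives integers $i_1<\cdots<i_{d-3}$ of alternating parity with $b_{i_k}(M)\neq0$. They lie between $d-5$ and $n-d+5$ by Theorem \ref{thm:A} and Poincar\'e duality. This proves Theorem \ref{thm:B}.

\section{Proofs of Corollaries \ref{cor:C} and \ref{cor:D}}\label{sec:Cor}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Suppose that $M=N\times N'$, and set $m=\dim N$. Since $M$ is orientable, so is $N$, and the K\"unneth formula gives $b_m(M)\neq0$. As $m>0$, Theorem \ref{thm:A} implies $m\geq d-5$.

Now suppose that $M=N\#\cdots\#N$. Again $N$ is orientable, so $M$ and $N$ have nonzero Betti numbers in the same degrees $0<i<n$. In particular, $M$ is not a rational homology sphere. If $d\geq7$, then Theorem \ref{thm:B} implies $s\geq d-3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
By Theorem \ref{thm:A} and the Hurewicz theorem, each of these manifolds has finite second homotopy group. Fang--Rong \cite{FR} and Petrunin--Tuschmann \cite{PT} proved that a closed, simply connected $n$--manifold with finite second homotopy group and $\delta\leq\sec\leq1$ has injectivity radius at least a positive constant depending only on $n$ and $\delta$. The diameter is at most $\pi/\sqrt\delta$ by the Bonnet--Myers theorem, so the second assertion follows from Cheeger's finiteness theorem.
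\end{proof}

\end{document}
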